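\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\add}{\mathrm{add}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\crho}{\check\rho}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
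\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Langlands-Shahidi factors]{Langlands-Shahidi factors and \\ the Fargues-Scholze correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a $p$-adic field, $G$ a quasi-split connected reductive group over $F$, and $M$ a maximal Levi subgroup. We prove that the Langlands-Shahidi $\gamma$-factors of a generic representation of $M(F)$ are the Langlands-Deligne $\gamma$-factors of its Fargues-Scholze parameter. There is no restriction on $G$, $M$ or $p$. In particular, the local Langlands correspondence for $\GL_n$ preserves all Langlands-Shahidi local factors, and the $\gamma$-factors of degrees $27$ and $56$ for $E_6$ and $E_7$ are Galois factors. The comparison is local. It realizes both sides by sheaves on the analytic multiplicative group, and rests on the fact that distinct translates of a Kloosterman sheaf admit no morphism between them.
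\end{abstract}

\maketitle

\section{Introduction}

\subsection{} Let $F$ be a finite extension of $\mathbb{Q}_p$, with Weil group $\cW_F$, uniformizer $\varpi$ and non-trivial additive character $\psi$. Let $G$ be a quasi-split connected reductive group over $F$, and $M$ the Levi component of a maximal parabolic subgroup. The action of ${}^{\rm L}M$ on the Lie algebra of the dual unipotent radical is a sum of irreducible representations $r_1, r_2, \ldots$. For an irreducible generic representation $\pi$ of $M(F)$, Shahidi \cite{Sh90} defined factors $\gamma(s,\pi,r_i,\psi)$ through intertwining operators on $G(F)$. They are expected to be Galois factors.

Fargues and Scholze \cite{FS} attach to every $\pi$ a semisimple parameter $\phi_\pi : \cW_F \to {}^{\rm L}M$. A Galois $\gamma$-factor depends only on the semisimplification of a representation, so the expected equality now makes sense for all groups. We prove it.

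\begin{theorem}\label{main}
For every pair $(G,M)$, every irreducible generic representation $\pi$ of $M(F)$ and every $i$,
\begin{equation}\label{maineq}
   \gamma(s,\pi,r_i,\psi) = \gamma(s,r_i \circ \phi_\pi,\psi).
\end{equation}
\end{theorem}

The consequences for $L$-functions, $\varepsilon$-factors and Plancherel measures are drawn in \S~\ref{consequences}.

\subsection{} For Rankin-Selberg products, \eqref{maineq} is part of the local Langlands correspondence for $\GL_n$ \cite{HT,He00}. For exterior and symmetric squares it was proved up to a root of unity by Henniart \cite{He10}, and exactly by Cogdell, Shahidi and Tsai \cite{CST}. Their method was extended to Asai factors by Shankman \cite{Sk} and to twisted squares by She \cite{She}. Henniart and Lomel\'i \cite{HL} proved \eqref{maineq} for Levi subgroups built from $\GL_1$ and $\GL_2$, including the Asai cube, and stated it for those built from any $\GL_n$. That paper is our starting point.

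These proofs compare two global functional equations, so they need automorphic forms matched with global Galois representations. Those of \cite{CST,Sk,She} also need stability under highly ramified twists, which has been established case by case by means of Bessel functions; see \cite{CPSS} and, for the exterior cube of $\GL_6$, the recent work of Deng and She \cite{DS}.

\subsection{Remark} Over a local field of positive characteristic, global parameters exist for all groups. There \eqref{maineq} follows from the work of Gan-Lomel\'i, Genestier-Lafforgue and Li-Huerta \cite{GL,GeL,LH}. We consider only characteristic zero.

\subsection{} Here is the plan of the proof. Consider the ratio of the two sides of \eqref{maineq} as a function of a twisting character $\chi$ of $F^\times$. We show in \S~\ref{proofmain} that it is $1$ for highly ramified $\chi$. The main point is that it is essentially independent of the ramified part of $\chi$. The characters of $\mathcal{O}_F^\times$ form a discrete set, so we need a connected space containing $F^\times$. We use the analytic group $\Gm$, which appears when functions on the Fargues-Fontaine curve are evaluated at a point $y$.

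A representation $\sigma$ of $\cW_F$ of dimension $n$ gives a sheaf on the space of functions with a pole of order $n$ at $y$. We push it forward to $\Gm$ by the leading coefficient. In \S~\ref{galois} we show that the result is essentially a continuous sum, over $b \in F^\times$, of the translates $\cK_b$ of a Kloosterman sheaf $\cK$. A function on $F^\times$ defines a section near $0$, whose components along the $\cK_b$ are given by the operator with Mellin transform $\gamma(1,\sigma\otimes\chi,\psi)$. A morphism to $\cK$ sees only the component at $b=1$.

In \S~\ref{corr} we view the intertwining operator as a correspondence on a stack of $G$-bundles with level structure at $y$. In \S~\ref{local} we show that every cohomology class of this correspondence produces a morphism to $\cK$, whose value near $0$ is the pairing of the class with the intertwining operator. Thus a test function annihilated by the Galois $\gamma$-factor is annihilated by the local coefficient. This gives the independence of $\chi$ (\S~\ref{prooftwist}).

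We rely on the correspondence for $\GL_n$ and on Shahidi's theory, but no representation is globalized. The sheaf $\cL_\psi$ below is Ramero's \cite{Ra}, in the form given by Ansch\"utz and Le Bras \cite{ALB}. Kloosterman sheaves over finite fields are due to Deligne and Katz \cite{Ka}, and the use of the top symmetric power of a curve to compute local constants goes back to Deligne. Zastava spaces are studied in \cite{BFGM} and, on the Fargues-Fontaine curve, in \cite{Ha}. The level structure is the Iwahori-Whittaker structure of \cite{BGMRR}. The vectors used for stability are modelled on Howe vectors and on those of \cite{MW}.

\section{LS method and Fargues-Scholze parameters}

\subsection{Notation}\label{notation} Fix an $F$-pinning of $G$, with Borel subgroup $B=TU$ and opposite $B^-=TU^-$. Roots are absolute roots. Let $\Sigma : U \to \Ga$ be the sum of the simple root coordinates. We write $\psi$ for $\psi\circ\Sigma$, and choose the pinning so that $\pi$ has a Whittaker functional $\lambda$ for this character. Let $P^\pm = MN^\pm$ be the two parabolic subgroups with Levi component $M$, with $N^+\subset U$. A subscript $M$ denotes intersection with $M$. Let $w$ be the Weyl element with $wU_Mw^{-1}\subset U$ and $wN^+w^{-1}\subset U^-$. Dots denote Tits representatives. Let $\beta_1,\ldots,\beta_n$ be the roots in $N^+$. The cocharacter $\mu=\sum\beta_j^\vee$ is central in $M$.

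Both sides of \eqref{maineq} are compatible with homomorphisms inducing an isomorphism of adjoint groups. We may therefore replace $G$ by $\Gm\times(G_{\rm sc}\times T_{\rm sc})/Z(G_{\rm sc})$, and assume the following.
\begin{itemize}
\item The derived group of $G$ is simply connected.
\item There is an $F$-rational cocharacter $\crho$ of $T$ with $\langle\alpha,\crho\rangle=1$ for all simple $\alpha$. Then $\crho-w^{-1}\crho=\mu$.
\item There is an $F$-rational character $\omega$ of $M$, with connected kernel $M^1$ and $\omega(M(F))=F^\times$, such that the weights of $r_i$ are the $\beta_j^\vee$ with $\langle\omega,\beta_j^\vee\rangle=i$.
\end{itemize}
We put $i_j=\langle\omega,\beta_j^\vee\rangle$, $n_i=\dim r_i$ and $d=\sum i_j$. Note that $n_1>0$. For a character $\chi$ of $F^\times$ we put $\pi_\chi=\pi\otimes(\chi\circ\omega)$.

Let $J(\pi)$ be the standard intertwining operator from ${\rm Ind}_{P^-}^G\pi$ to ${\rm Ind}_{P^+}^G\pi$. These representations have Whittaker functionals $\lambda^-$ and $\lambda^+$, given by the stable integrals of $\lambda(f(u))\psi(u)^{-1}$ and $\lambda(f(\dot w^{-1}u))\psi(u)^{-1}$ over the open $U(F)$-orbits. We define $\Gamma(\pi)$, the inverse of the local coefficient, by
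\[ \lambda^+\circ J(\pi)=\Gamma(\pi)\,\lambda^-. \]

\subsection{Properties of LS $\gamma$-factors}\label{LS} We use the following results of \cite[\S\S~3--4]{Sh90}, with the factors normalized so that (iv) holds.
\begin{enumerate}
\item[(i)] \emph{(Local coefficient).} $\Gamma(\pi)$ is the product of $\prod_i\gamma(1,\pi,r_i,\psi)$, a constant, and the value of the central character of $\pi$ at a fixed element. Twisting $\pi$ by $|\omega|^z$ replaces $s$ by $s+iz$ in $\gamma(s,\pi,r_i,\psi)$.
\item[(ii)] \emph{(Induction).} For $i\geq2$, the factor for $r_i$ is the factor for $r_1$ of a pair with fewer constituents.
\item[(iii)] \emph{(Multiplicativity).} The factors of $\pi$ are products of factors of its supercuspidal support, according to the restriction of the $r_i$.
\item[(iv)] \emph{(Principal series).} Equality \eqref{maineq} holds for principal series.
\end{enumerate}

\subsection{Properties of the Galois $\gamma$-factors}\label{Gal}
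\begin{enumerate}
\item[(v)] \emph{(Parameters).} The map $\pi\mapsto\phi_\pi$ is compatible with class field theory, twists, central characters, parabolic induction, products, restriction of scalars, and homomorphisms inducing an isomorphism of adjoint groups. For $\GL_k$ it is the semisimplification of the usual correspondence \cite[Theorem~I.9.6]{FS}.
\item[(vi)] \emph{(Coefficients).} The parameter is independent of the auxiliary prime $\ell$ \cite{Sc25}. As excursion operators are defined integrally, it commutes with reduction modulo $\ell$.
\item[(vii)] \emph{(Godement-Jacquet).} If $\sigma$ is irreducible, $\gamma(s,\sigma\otimes\chi,\psi)$ is the Godement-Jacquet factor of the corresponding supercuspidal representation twisted by $\chi$ \cite{GJ,HT,He00}.
\item[(viii)] \emph{(Stability).} Two representations of $\cW_F$ with the same dimension and determinant have the same $\gamma$-factor after a sufficiently ramified twist \cite[Lemme~4.16]{De}.
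\end{enumerate}

\section{Proof of Theorem~\ref{main}}\label{proofmain}

\subsection{} By a \emph{twist} of $r_i$ we mean a representation of ${}^{\rm L}M$, defined over $\overline{\mathbb{Q}}$, with the same restriction to $\widehat M$ as $r_i$. The following theorem is proved in \S\S~\ref{galois}--\ref{prooftwist}. Allowing twists spares us the computation of several Tate twists and signs.

\begin{theorem}\label{twist}
There are twists $r_i'$ of the $r_i$ with the following property. Let $\pi$ be generic and defined over $\overline{\mathbb{Q}}$, and either supercuspidal or an irreducible principal series induced from a regular character. Then
\[ c(\pi,\chi)=\Gamma(\pi_\chi)\Big/\prod_i\gamma\big(1,(r_i'\circ\phi_\pi)\otimes\chi^i,\psi\big) \]
depends only on $\chi(-1)$ and $\chi(\varpi)$.
\end{theorem}

The second ingredient is stability.

\begin{proposition}\label{stab}
Let $\pi_1$, $\pi_2$ be irreducible and generic, with the same central character. Then $\Gamma(\pi_{1,\chi})=\Gamma(\pi_{2,\chi})$ for all sufficiently ramified $\chi$.
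\end{proposition}

\begin{proof}
Identify $\mathfrak g$ with its dual by an invariant form. Let $\mathsf f\in\mathfrak u^-$ be the sum of negative simple root vectors representing $d\Sigma$, and $\mathsf f_M$ its component in $\mathfrak m$. Let $\zeta$, central in $\mathfrak m$, represent $d\omega$; its centralizer is $M$. Put $\xi=\mathsf f+\zeta$. By Kostant's theorem there is $u_0\in U(F)$ with ${\rm Ad}(u_0)\xi=\mathsf f+{\rm Ad}(\dot w)\zeta$. Put $g_0=\dot w^{-1}u_0$. Then $\xi$ is $N^-$-conjugate to $\zeta+\mathsf f_M$, and ${\rm Ad}(g_0)\xi$ is $N^+$-conjugate to it. The centralizer of $\zeta+\mathsf f_M$ lies in $B_M^-$, so
\begin{equation}\label{g0}
 g_0\in N^+B_M^-N^-.
\end{equation}

Choose $a\in F^\times$ with $\chi(\exp z)=\psi(az)$ on a fixed neighbourhood of $0$; $|a|$ tends to infinity with the conductor of $\chi$. Conjugation by $\crho(a)$ replaces $\psi$ on $U(F)$ by $\psi^a=\psi(a\,\cdot)$. As $\mu$ is central, this multiplies the two numbers $\Gamma(\pi_{k,\chi})$ by the same factor. Averaging against $\psi$ over a large compact subgroup of $U_M(F)$ gives vectors in the $\pi_k$ whose Whittaker functions $W_k$ agree on $T(F)$ and equal $1$ at $1$. Let $v_k$ and $W_k^a$ be the conjugated vectors and functions. For $\bar u$ in a given compact subset of $U_M^-(F)$ and $|a|$ large, $W_k^a(ut\bar u)=\psi^a(u)W_k(t)$. Hence
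\begin{equation}\label{Wa}
 W_1^a=W_2^a \text{ on any given compact subset of } U_MB_M^-, \text{ for $|a|$ large.}
\end{equation}

Fix a lattice $\mathfrak L\subset\mathfrak g$ adapted to the root decomposition, and a large integer $m$. For $|a|$ large, $\mathsf K=\exp(a^{-1}\varpi^{-m}\mathfrak L)$ is a group, with the character $\vartheta(\exp Y)=\psi(a\langle\xi,Y\rangle)$. Let $f_k\in{\rm Ind}_{P^-}^G\pi_{k,\chi}$ be the $\vartheta$-eigenvector supported on $P^-\mathsf K$ whose value at $1$ is the $\vartheta$-average of $v_k$ over $\mathsf K\cap M$. Since $\vartheta=\psi^a$ on $\mathsf K\cap U$ and $\vartheta=\chi\circ\omega$ on $\mathsf K\cap B^-$, we have $\lambda^-(f_k)={\rm vol}(\mathsf K\cap N^+)$.

We claim that $Jf_k$ is supported in any prescribed neighbourhood of $P^+g_0$, once $m$ and then $|a|$ are large. Let $g$ lie in a fixed compact set of representatives, with $Jf_k(g)\neq0$. This vector is an eigenvector for $P^+\cap g\mathsf Kg^{-1}$. So ${\rm Ad}(g)\xi\in\zeta+\eta+\mathfrak n^++O(\varpi^m)$, where $\eta\in\mathfrak m$ defines a character that occurs in $\pi_k$. Now $\pi_k$ is generated by a vector fixed by an open subgroup, so this character is trivial on the intersection of its domain with a conjugate of that subgroup. This means that $\eta\in a^{-1}{\rm Ad}(M(F))\mathfrak L_0+O(\varpi^m)$ for a fixed lattice $\mathfrak L_0$. In the limit $\eta$ is nilpotent. Then the semisimple part of ${\rm Ad}(g)\xi$ is $N^+$-conjugate to $\zeta$, which forces $g\in P^+g_0$.

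Thus $\lambda^+(Jf_k)$ is an integral over $\mathsf K$ and over a small neighbourhood of $u_0$. Its integrand depends on $k$ only through $W_k^a$, evaluated near the $M$-component of $g_0$. By \eqref{g0} and \eqref{Wa} it is independent of $k$.
\end{proof}

\subsection{} We first show that $r_i'\simeq r_i$. Let $\pi$ be induced from a character $\upsilon$ of $T(F)$. Then $\bigoplus r_i\circ\phi_\pi$ is the sum, over the Galois orbits of roots $\beta$ in $N^+$, of the representations induced from $(\upsilon\circ\beta^\vee)\eta_\beta$. Here $\eta_\beta$ is a fixed character of $F_\beta^\times$, and $F_\beta$ is the field of definition of $\beta$. The same holds for the $r_i'$, with characters $\eta_\beta'$. The function $c(\pi,\chi)$ has no zero or pole for highly ramified $\chi$, hence none at all by Theorem~\ref{twist}.

The map $F_\beta^\times\to T(F)$ is injective. So we can choose $\upsilon$ such that $\gamma(1,(\upsilon\circ\beta^\vee)\eta_\beta)=0$, and otherwise general. The factors for the other orbits are then finite and non-zero. (In a relative root system of type $BC$ we treat the divisible root first, after which its factors cancel.) By (i) and (iv), $\gamma(1,(\upsilon\circ\beta^\vee)\eta'_\beta)$ must vanish too, so $\eta_\beta'=\eta_\beta$. Applying this to highest weight lines gives $r_i'\simeq r_i$.

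\subsection{} By (iii) and (v) we may assume in Theorem~\ref{main} that $\pi$ is supercuspidal. After an unramified twist it is defined over $\overline{\mathbb{Q}}$. Choose a principal series $\pi_0$ as in Theorem~\ref{twist}, with the same central character. The determinant of $r_i\circ\phi_\pi$ depends only on the central character. By Proposition~\ref{stab} and (viii), $c(\pi,\chi)=c(\pi_0,\chi)$ for highly ramified $\chi$. By Theorem~\ref{twist} this holds for all $\chi$. Taking $\chi$ unramified and using (i) and (iv), we get
\[ \prod_i\gamma(1+iz,\pi,r_i,\psi)=\prod_i\gamma(1+iz,r_i\circ\phi_\pi,\psi). \]
By (iii) this extends to all generic $\pi$. Theorem~\ref{main} follows from (ii), by induction on the number of constituents. \qed

\section{Galois $\gamma$-factors and Kloosterman sheaves}\label{galois}

\subsection{Conventions}\label{conv} We work with diamonds and v-stacks over ${\rm Spd}\,\mathbb{C}_p$, and with the six functors of \cite{Sc17,GHW}. Functors are derived, and ``smooth'' means cohomologically smooth. Along a torsor under a locally profinite group we integrate by Haar measure. On a classifying stack, compactly supported cohomology is group homology.

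The coefficient field is $\Lambda=\overline{\mathbb{F}}_\ell$. The prime $\ell$ is large in terms of $G$ and of the finitely many representations and functions over $\overline{\mathbb{Q}}$ under consideration. So $\ell>n$, $\ell$ is banal, these objects have reductions modulo $\ell$, and the irreducible ones stay irreducible. We keep the same names for the reductions.

Let $y$ be the point of the Fargues-Fontaine curve given by $\mathbb{C}_p$, and $t$ a local parameter at $y$. Let $B_k$ be the Banach-Colmez space of functions on the curve with a pole of order at most $k$ at $y$, and let $\theta:B_k\to\mathbb{A}^1$ send $\Delta$ to $(t^k\Delta)(y)$. Then $\Div^k=(B_k\setminus0)/F^\times$, and $B_k\setminus 0$ contains the constants $F^\times$ as its fibre over $ky$. We put $X=\Div^1$. Representations of $\cW_F^k$ give local systems on $X^k$. The sequence
\[ 0\to F\to B_1\xrightarrow{\theta}\mathbb{A}^1\to0 \]
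and $\psi$ define a character sheaf $\cL_\psi$ on $\mathbb{A}^1$. It is trivial on small discs and non-constant on large ones.

A modification between trivial $M$-bundles is a meromorphic $M$-valued function $\Phi$ on the curve. For a representation $V$ of $({}^{\rm L}M)^k$ with Satake sheaf $\cS_V$, we denote by $T_V$ the Hecke operator with kernel $\cS_V$. We take the convention under which the Weil action on $T_V\pi$ involves $V\circ\phi_\pi$. The opposite convention would replace the Weil representations in \S\S~\ref{galois} and \ref{prooftwist} by their duals, for $M$ and $\GL_k$ at once, and change nothing else.

\subsection{Kloosterman sheaves} Let $\kappa:\Gm^n\to\Gm$ be given by $\kappa(g)=\prod g_j^{i_j}$, and put $\cL=\cL_\psi(\sum g_j)$. The letter $j$, as a map, always denotes the inclusion of the complement of the evident divisor. The product of the boundary classes of the coordinates is a class
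\[ \xi\in H^n_{\{0\}}(\mathbb{A}^n,j_!\Lambda)=H^n_{\{0\}}(\mathbb{A}^n,j_!\cL). \]
For a complex $C$ on $\Gm$ we have $H^n_{\{0\}}(\mathbb{A}^1,j_!C)=H^{n-1}(j_*C)_0$, and this maps to the germs at $0$ of sections of $H^{n-1}(C)$. So the push-forward of $\xi$ defines a germ $k_0$ of a section of
\[ \cK=R^{n-1}\kappa_!\cL. \]
Let $\cK_b$ be the pull-back of $\cK$ under multiplication by $b$. We write $\DD$ for a small open disc around $1$, viewed as a subgroup of $\Gm$. A sheaf on $\Gm$ is \emph{negligible} if it becomes constant on a Kummer covering. Negligible sheaves are stable under kernels, cokernels and extensions.

\begin{lemma}\label{Kl}
\begin{enumerate}
\item[(a)] $\kappa_!\cL=\kappa_*\cL=\cK[1-n]$, and $\cK$ is a local system of finite rank.
\item[(b)] On $0<|a|<A$, $\cK$ is $\DD$-equivariant for $\DD$ small. Near $0$ it becomes constant on a Kummer covering.
\item[(c)] $k_0\neq0$.
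\item[(d)] Let $\cG$ be a fixed negligible sheaf, or $\cK_b$ with $b$ in a fixed compact subset of $F^\times\setminus\{1\}$. For $A$ large, there is no non-zero morphism between $\cK$ and $\cG$ over $0<|a|<A$, in either direction.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an additive open disc on which $\cL_\psi$ is non-constant. If it acts on a space, and a sheaf is equivariant with character $\cL_\psi$, then the cohomology of this sheaf vanishes, with or without supports. Where $g_k$ is bounded and $g_j$ is large enough, such an action is
\[ g_j\mapsto g_j+x,\qquad g_k\mapsto g_k(1+x/g_j)^{-i_j/i_k}. \]
It preserves $\kappa$ and all absolute values. Over $|a|<A$, these regions cover the complement of a set $\max|g_j|\leq R$, which is proper over $\Gm$. So $\kappa_!\cL=\kappa_*\cL$, and the same holds after tensoring $\cL^{\pm1}$ with any complex pulled back from $\Gm$. By Verdier duality $\kappa_!\cL$ is therefore dualizable, that is, locally constant and perfect. Artin vanishing \cite[\S~7]{BM} and duality place it in degree $n-1$. This proves (a).

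On the bounded region just found, $\cL$ is invariant under multiplication by a small $\DD$ of a coordinate with $i_j=1$. It also has finite monodromy there. So $\cK$ is trivialized near $0$ by a finite \'etale covering, which is Kummer on a smaller punctured disc \cite{Lu}. This proves (b). Since $\cL_\psi$ has no compactly supported cohomology on $\mathbb{A}^1$, the image of $\xi$ generates $H^n_c(\Gm^n,\cL)=\Lambda$. With (a), this proves (c).

For (d), it suffices to show that $\cK^\vee\otimes\cG$ and $\cK\otimes\cG^\vee$ have no compactly supported cohomology on an annulus of large radius. For $\cG=\cK_b$ we must consider $\cL_\psi(\sum g_j'-\sum g_j)$ on the locus $\kappa(g')=b\kappa(g)$. The action above lets us discard the points where some coordinate is at most a given bound. At the other points some $g_j'/g_j$ is bounded away from $1$, so $g_j'-g_j$ is large. There we multiply $g_j$ and $g_j'$ by $1+x/(g_j'-g_j)$. For $\cG$ negligible, we translate the largest coordinate.
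\end{proof}

\subsection{Sections near $0$}\label{germs} Let $\cT_k=X^k\times_{\Div^k}(B_k\setminus0)$, with its map $\Delta_k$ to $B_k$. Put
\[ \cT=\prod_i\cT_{n_i},\qquad \Delta=\prod_i\Delta_{n_i}^{\,i}:\cT\to B_d,\qquad a=\theta\circ\Delta. \]
The group $\fS=\prod S_{n_i}$ acts on $\cT$. The fibre $\cT_y$ of $\cT\to X^n$ over $(y,\ldots,y)$ is $\prod_iF^\times$; we give it the additive Haar measure $dz$. As above there is a boundary class $\xi$ of degree $n$ on $X^n$, supported at $(y,\ldots,y)$. The group $\fS$ acts on it by the sign character.

Let $H$ be a complex of local systems on $X^n$, $\mathsf v\in H^0(H_y)$ and $f\in C_c^\infty(\cT_y)$. The class $f\xi\otimes\mathsf v$ of $j_!H$ on $\cT$ has compact support in $\cT_y$. Pushing it forward by $a$, we get a germ at $0$
\[ \iota(f,\mathsf v)\ \text{ of a section of }\ R^{n-1}a_!H \text{ on } \Gm. \]

Now let $\sigma_i$ be semisimple representations of $\cW_F$ of dimensions $n_i$. List all their irreducible constituents as $\varsigma_l$, where $\varsigma_l$ comes from $\sigma_{i(l)}$. Suppose given $f_l,h_l\in C_c^\infty(F^\times)$ with
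\begin{equation}\label{fh}
 \gamma(1,\varsigma_l\otimes\chi,\psi)\int f_l(b)\chi(b)\,db=\int h_l(b)\chi(b)^{-1}d^\times b
\end{equation}
for all $\chi$. Let $f\in C_c^\infty(\cT_y)$ be the product over $i$ of the multiplicative convolutions of the $f_l$ with $i(l)=i$.

\begin{proposition}\label{rigid}
Let $H$ be a bounded complex of finite-dimensional representations of $\cW_F^n\rtimes\fS$, in degrees $\leq0$. Assume that:
\begin{enumerate}
\item[(a)] for each factor $\cW_F$, the irreducible subquotients of $H^*(H)$ are among the $\varsigma_l^\vee$;
\item[(b)] the sign-isotypic part of $H^*(H)$ is a line $\Lambda\mathsf v$ in degree $0$, and for $x\in\Lambda[\cW_F]$ the element $x^{\otimes n_i}$ of the $i$-th block acts on it by $\det(x\,|\,\sigma_i^\vee)$;
\item[(c)] $\prod b_l^{i(l)}\neq\pm1$ whenever $b_l\in{\rm supp}\,h_l$ for all $l$.
\end{enumerate}
Then, for $A$ large, every morphism $R^{n-1}a_!H\to\cK_{\pm1}$ over $0<|a|<A$ annihilates $\iota(f,\mathsf v)$.
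\end{proposition}

\begin{proof}
{\bf 1)} Let $\varsigma$ be one of the $\varsigma_l$, of dimension $k$, and $\pi'$ the supercuspidal representation of $\GL_k(F)$ with parameter $\varsigma^\vee$. On the corresponding component of the stack of parameters, the universal representation is an unramified twist of $\varsigma^\vee$ tensored with a line bundle. Symmetric unramified twists become trivial on $\cT_m$. So the spectral action \cite[\S~X.1]{FS} gives an $S_m$-equivariant isomorphism over $\cT_m$
\[ T_{{\rm std}^{\boxtimes m}}\pi'\simeq(\varsigma^\vee)^{\boxtimes m}\otimes\pi_m'. \]
Here $\pi'_m\neq0$ is supported on the semistable bundle $E_m$ of degree $-m$, and $\pi'_k=\pi'$. The $S_m$-invariant part of the direct image of the kernel over $\Div^m$ is, up to shift and twist, the constant sheaf on the space of injections $\Phi:E_m\to\mathcal{O}^k$. Indeed, as in \cite{La}, the Satake sheaves of the symmetric powers are constant on their supports. The function $a$ is $\det\Phi(y)$.

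If $m>k$, evaluation at $y$ makes ${\rm Hom}(E_m,\mathcal{O}^k)$ a torsor over $\Mat_k$ under a positive Banach-Colmez space. As $\det:\GL_k\to\Gm$ is a trivial fibration, we conclude:
\begin{equation}\label{neg}
 \big(a_!(\varsigma^\vee)^{\boxtimes m}\big)^{S_m}\ \text{has constant cohomology sheaves on $\Gm$ for } m>k.
\end{equation}

\noindent{\bf 2)} Let $m=k$. Then $\Phi\in\Mat_k(B_1)$, and $\theta$ makes this space a $\Mat_k(F)$-torsor over $\Mat_k$. The product of $\xi$ with the inclusion $\det\to{\rm std}^{\otimes k}$ is $S_k$-invariant. So it defines a non-zero class of degree $k^2$ of $j_!\Lambda$ on the Hecke space, supported at the central modification $\Phi\in\GL_k(F)$. The classes with this degree and support form a line, dual to $H^{k^2}(\GL_k)$. This line is spanned by $\theta^*\xi'$, where $\xi'$ generates $H^{k^2}_{\{0\}}(\Mat_k,j_!\Lambda)$.

Let $\Psi\in C_c^\infty(\GL_k(F))$. A vector and a covector of $\pi'$ give a matrix coefficient $\mathsf c$ of $\pi'^\vee$, and a map from the cohomology of $\Mat_k(B_1)$ over $\Gm$ to $a_!(\varsigma^\vee)^{\boxtimes k}$. By what precedes, it sends $\Psi\,\theta^*\xi'$ to a non-zero multiple of the germ attached to the sign vector and to the function
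\begin{equation}\label{GJf}
 b\mapsto|b|^{(k-1)/2}\int_{\det\Phi=b}\Psi(\Phi)\,\mathsf c(\Phi).
\end{equation}
The power of $|b|$ arises as follows. The dualizing sheaves of $\Mat_k(B_1)$ and $B_k$ are trivialized by additive Haar measures, which transform by $|\det|^k$ and $|\det|$. The Satake kernel is the square root of their ratio.

The Mellin transform of \eqref{GJf} against $\chi(b)\,db$ is the Godement-Jacquet integral at $s=1$. So, by (vii) and \eqref{fh}, $f_l$ is a sum of functions \eqref{GJf} in which the Fourier transform $\widehat\Psi$ is supported on $\det^{-1}({\rm supp}\,h_l)$. For $k>1$ we take for $\widehat\Psi$ a matrix coefficient times a function of $\det$; then $\Psi$ has compact support in $\GL_k(F)$ \cite[\S~5]{GJ}.

By Fourier transform along the fibres, $\theta_!\Lambda$ is the direct image of $\cL_\psi({\rm tr}\,\zeta g)$ from $\Mat_k\times\Mat_k(F)\ni(g,\zeta)$. The class $\Psi\,\theta^*\xi'$ lies in the summand $\pm\zeta\in{\rm supp}\,\widehat\Psi$, because its formation commutes with translations. For invertible $\zeta$, the direct image of $\cL_\psi({\rm tr}\,\zeta g)$ by $\det$ is a shift of the translate by $\det\zeta$ of the Kloosterman sheaf in $k$ variables. This follows from the Bruhat decomposition of $\zeta g$, in which all cells except the Borel subgroup are acyclic.

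We now convolve over $l$. Let $H_0$ be induced from $\boxtimes_l(\varsigma_l^\vee)^{\boxtimes\dim\varsigma_l}$ to $\cW_F^n\rtimes\fS$, and let $\mathsf v_0$ span its sign-isotypic line. We have shown that $\iota(f,\mathsf v_0)$ lies in the image of a sheaf $\cF_h\to R^{n-1}a_!H_0$. By Lemma~\ref{Kl}(b), over $|a|<A$ the sheaf $\cF_h$ is a union of finite sums of sheaves $\cK_b$. By (c), these $b$ lie in a compact subset of $F^\times\setminus\{\pm1\}$ that is independent of $A$.

\medskip

\noindent{\bf 3)} The germ $\iota(f,\mathsf v)$ is $\fS$-invariant, so we may pass to invariants. An irreducible constituent of $H^*(H)$ is induced from an external product of terms $(\varsigma^\vee)^{\boxtimes m}\otimes[\nu]$, where $\nu$ is a partition of $m$. Its sign-isotypic part is the tensor product of the Schur functors of the $\varsigma^\vee$ for the transposed partitions.

If this part is zero, some $\nu$ has a row of length greater than $\dim\varsigma$. Then, by \eqref{neg}, the contribution of the constituent is a summand of a convolution with a negligible complex, and is negligible. By (b), exactly one constituent $H_1$ has a non-zero sign-isotypic part, which is a line. So all rows of its partitions have length $\dim\varsigma$. By (b) and the Brauer-Nesbitt theorem, the number of rows is the multiplicity of $\varsigma$ in the corresponding $\sigma_i$. Hence $H_1$ is the summand of $H_0$ containing $\mathsf v_0$.

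Filter $H$ by its constituents, and let $H^\flat\to H$ be the step whose last graded piece is $H_1$. The vector $\mathsf v$ comes from $H^\flat$. The map $(R^{n-1}a_!H^\flat)^\fS\to(R^{n-1}a_!H_1)^\fS$ has negligible kernel and cokernel. We apply Lemma~\ref{Kl}(d) three times. A morphism to $\cK_{\pm1}$ factors through the image of this map; the sheaf $\cF_h$ maps into that image; and the composite $\cF_h\to\cK_{\pm1}$ is zero.
\end{proof}

\section{The intertwining operator as a correspondence}\label{corr}

\subsection{} Let $L^+G\subset LG$ be the loop groups at $y$, and $B_e=\bigcup B_k$. Let $G_1\subset\cI\subset L^+G$ be the preimages of $1$ and of $U$ under reduction modulo $t$. By Beauville-Laszlo gluing,
\[ \cB=G(B_e)\backslash LG/G_1 \]
is the stack of $G$-bundles with a trivialization of the fibre at $y$. Let $x_0$ be its point $t^{-\crho}$.

Fix a small $\DD$ and put $K=\DD\cap F^\times$. Let $L^+_\DD P^\pm$ be the open subgroup of $L^+P^\pm$ where $\omega$ reduces into $\DD$, and $P^\pm_K$ its intersection with $P^\pm(F)$. Put
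\[ \Omega=L^+G\,t^{-\crho}\,\cI,\qquad \Omega^-=L^+_\DD P^-\,t^{-\crho}\,\cI,\qquad \Omega^+=L^+_\DD P^+\,\dot w^{-1}t^{-\crho}\,\cI. \]
We refer to the conditions involving $\DD$ as the \emph{level conditions}. Since $t^{-\crho}\cI t^{\crho}$ contains $L^+U$, the $\Omega^\pm$ are open in $\Omega$. The space $\Omega/\cI$ is smooth of dimension
\[ e=\dim T+\sum_{\alpha>0}(\langle\alpha,\crho\rangle+1). \]
Applying $\Sigma$ to the reduction of the factor in $\cI$ gives a well-defined function on $\Omega$. We denote the pull-back of $\cL_\psi^{\pm1}$ again by $\cL_\psi$, with the sign chosen so that \eqref{stalk} holds. Consider
\[ \cE^\pm=P_K^\pm\backslash\Omega^\pm/G_1\ \xrightarrow{\ q^\pm\ }\ G(F)\backslash\Omega/G_1\ \xrightarrow{\ p\ }\ \cB,\qquad p^\pm=p\circ q^\pm. \]
Let $\pi$ be as in Theorem~\ref{twist}, and $\pi^\pm=\pi\otimes\delta_{P^\pm}^{1/2}$. We get sheaves $\cL^\pm=\pi^\pm\otimes\cL_\psi$ on $\cE^\pm$.

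The group $\widetilde U=U(B_e)\cap t^{-\crho}L^+U\,t^{\crho}$ is an iterated extension of positive Banach-Colmez spaces. The fibre of $p$ over $x_0$ is $U(F)\backslash\widetilde U$. Hence, up to a fixed shift, for a representation $V$ of $G(F)$ we have
\begin{equation}\label{stalk}
 p_!(V\otimes\cL_\psi)_{x_0}=V_{U,\psi},\qquad\text{and likewise}\qquad (p^\pm_!\cL^\pm)_{x_0}=\pi_{U_M,\psi}.
\end{equation}

Let $\overline\cB\to\cB$ classify degenerate $P^+$-reductions, in Pl\"ucker coordinates, of the degree occurring in $\cE^+$. It is closed in a projectivized Banach-Colmez space, hence proper \cite[\S~II.3]{FS}. The map $p^+$ factors through $\bar q:\cE^+\to\overline\cB$.

\begin{lemma}\label{clean}
The map $\bar q_!\cL^+\to\bar q_*\cL^+$ is an isomorphism over $x_0$. In particular $(p^+_*\cL^+)_{x_0}=\pi_{U_M,\psi}$.
\end{lemma}

\begin{proof}
The group $U$ acts on the trivialization at $y$, and $\bar q_*\cL^+$ is equivariant with character $\cL_\psi$. Take a geometric point over $x_0$, and let $\mathsf p$ be the saturation of its reduction.

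Suppose that $\mathsf p(y)$ is not in the open $U$-orbit. Then $U$ has a subgroup $\Ga$, with $\Sigma|_{\Ga}\neq0$, inside the unipotent radical $N_{\mathsf p}(y)$ of the stabilizer of $\mathsf p(y)$ \cite[\S~1]{CS}. Along the orbit of this $\Ga$, our sheaf is $\cL_\psi$ tensored with its stalk. Choose a point $y'\neq y$ where the reduction is non-degenerate. Modifications at $y'$ by the unipotent radical of the reduction, with bounded poles, form a smooth groupoid. It acts on a neighbourhood of our point, and compatibly on $(\cE^+,\cL^+)$. By smooth base change, $\bar q_*\cL^+$ is constant along its orbits. Now take the sections of $N_{\mathsf p}$ with poles of large bounded order at $y'$ and value at $y$ in $\Ga$. They form an extension of $\Ga$ by a connected group. Acting by the value of such a section is the same as modifying at $y'$ by the section. So our sheaf is also constant along the $\Ga$-orbit, and its stalk is zero.

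Suppose that $\mathsf p(y)$ is in the open orbit. Pair $\mathsf p$ with the canonical $B$-reduction of the bundle $x_0$. We get a non-zero section of a line bundle whose degree is minus the defect. So there is no defect, and $\mathsf p$ comes from $\widetilde U$. Near such a point, $\bar q$ is a smooth base change of the analogous map for $M$. The source of that map is open in the proper Hecke correspondence of $M$-modifications bounded by $\crho$ (up to a central coweight). In the fibre over our point, it is the open orbit of $\cI_M$ in the Schubert variety. The other orbits are indexed by coweights that are not strictly dominant. Their stabilizers contain a root subgroup on which $\Sigma\neq0$, so the stalks vanish there, as in \cite[\S~3]{BGMRR}.
\end{proof}

\subsection{} For $\gamma=n^+\Phi^{-1}n^-$ in the big cell $N^+MN^-$, put $\Delta(\gamma)=\omega(\Phi)$. This extends to a regular function on $G$, which vanishes off the big cell. Consider the stack
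\[ \cY=\big\{(\gamma,h)\in G(B_e)\times\Omega^-/\cI \ :\ \gamma h\in\Omega^+/\cI\big\}\big/(P_K^+\times P_K^-). \]
It is the quotient of $\cE^-\times_\cB\cE^+$ by $U$. On it, $\Delta(\gamma)$ lies in $B_d$ and is defined up to $K$. Let $\cF$ be the sheaf on $\cY$ given by $\pi^-\boxtimes(\pi^-)^\vee$ and $\cL_\psi(h)\otimes\cL_\psi(\gamma h)^{-1}$.

The \emph{spherical locus} is the closed substack where $\gamma\in G(F)$. There the factor involving $\cL_\psi$ is trivial, and $h$ runs through an open subset of $\Omega/\cI$. For $\eta\in H_c^{2e}(\cY,\cF)$ and $b\in F^\times$, we define $s_\eta(b)\in\Lambda$ as follows. We restrict $\eta$ to the part of the spherical locus where $\Delta=b$, take the trace along $h$, and pair $\pi^-$ with its dual through $\pi^-(\Phi^{-1})$.

For $\varphi\in C_c^\infty(F^\times)$, put $\widehat\varphi(\chi)=\int\varphi(b)\chi(b)\,d^\times b$.

\begin{proposition}\label{vanish}
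Let $\varphi$ be $K$-invariant with algebraic values, and assume that $\widehat\varphi(\chi)J(\pi_\chi)$ is regular in $\chi$. If $\int\varphi(b)s_\eta(b)\,d^\times b=0$ for all $\eta$, then
\[ \int\widehat\varphi(\chi)\,\Gamma(\pi_\chi)\,d\chi\equiv0\pmod\ell, \]
the integral being over the unitary characters of $F^\times$.
\end{proposition}

\begin{proof}
Let $V^\pm$ be compactly induced from the representation $\pi^\pm$ of $P_K^\pm$. The kernel $\varphi(\Delta(\gamma))\pi^+(\Phi^{-1})$ on $G(F)$ defines an operator $J_\varphi$ on $V^-$, whose Mellin transform is a constant times $\widehat\varphi(\chi)J(\pi_\chi)$. By assumption it maps $V^-$ to $V^+$. Define $\lambda^\pm$ on $V^\pm$ by the integrals of \S~\ref{notation}. Choose $f\in V^-$ supported on $P_K^-U(F)$, with $\lambda^-(f)=1$. By Mellin inversion, the integral in the statement is $\lambda^+(J_\varphi f)$ times an $\ell$-adic unit.

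We have morphisms $q^-_!\cL^-\to V^-\otimes\cL_\psi\to V^+\otimes\cL_\psi\to q^+_*\cL^+$, the middle one being $J_\varphi$. Together with $p_!\to p_*$, they give
\[ \mathbf J_\varphi:\ p^-_!\cL^-\longrightarrow p^+_*\cL^+. \]
At $x_0$ the last morphism gives a map $V^+_{U,\psi}\to\pi_{U_M,\psi}$. By Lemma~\ref{clean}, on functions supported in the open cell $P^+\dot w^{-1}U$ it is integration over $P^+_K\dot w^{-1}U$. These functions span $V^+_{U,\psi}$ \cite[\S~1]{CS}. So the composite of this map with $\lambda$ is $\lambda^+$. It therefore suffices to show that $\mathbf J_\varphi=0$.

The stack $\cE^+$ is smooth over the classifying stack of $\omega^{-1}(K)\subset M(F)$, and $\pi$ is admissible. So base change and Poincar\'e duality identify ${\rm Hom}(p^-_!\cL^-,p^+_*\cL^+)$ with the dual of $H_c^{2e}(\cY,\cF)$. The passage from $\pi^+$ to $\pi^-$ comes from the Haar measure on $N^+(F)$. The transformation $p_!\to p_*$ corresponds to restriction to the diagonal of $p$, which is the spherical locus. Hence $\mathbf J_\varphi$ corresponds, up to a unit, to $\eta\mapsto\int\varphi(b)s_\eta(b)\,d^\times b$.
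\end{proof}

\section{A local computation}\label{local}

\subsection{The local model}\label{model} For $\Delta\in B_d\setminus0$, let $D\in\Div^d$ be its divisor of zeros as a section of $\mathcal{O}(dy)$. In this section loop groups are taken along $D+y$. The subgroup $\cI$ and the level conditions still refer to the value at $y$, and $t^\nu$ denotes a modification at $y$ only. Let $Y$ be the space over $B_d\setminus0$ of pairs
\[ \Phi\in LM/L^+M^1 \text{ with } \omega(\Phi)=\Delta,\qquad g\in(LN^-\Omega^-\cap\Phi\,LN^+\Omega^+)/\cI. \]
The two expressions of $g$ give a rank one sheaf $\cL_\psi\otimes\cL_\psi^{-1}$ on $Y$, which we denote by $\cL$. The map $\Phi\mapsto\Phi t^\mu$ embeds the space of $\Phi$ in the Grassmannian $\Gr_M$. Let $\cM$ be the direct image with compact supports of $\cL$ on $\Gr_M$. It is $L^+M^1$-equivariant.

Given $(\gamma,h)$ in $\cY$ with $\Delta(\gamma)=\Delta$, write $\gamma=n^+\Phi^{-1}n^-$ away from $D+y$, and put $g=n^-h$. Torsors under $N^\pm$ on the curve are v-locally trivial. So this identifies the pull-back of $\cY$ to $B_d\setminus0$ with the pull-back of $Y$ to the stack $M^1(F)\backslash\{\Phi\}/M^1(F)$ of global modifications.

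When $\Delta=b$ is constant, $\Gr_M$ has the \emph{central point} $t^\mu$, given by $\Phi\in L^+M$. The spherical locus corresponds to the closed subspace $g\in\Omega/\cI$ of the fibre of $Y$ over this point. Restriction and trace give the \emph{spherical trace} $H^{2e}(\cM_{b,t^\mu})\to\Lambda$.

For $z\in\cT_y$, pairing with $\xi$ and pushing forward by $a$ defines a map
\[ \res:\ H^{n-1}(j_*a^*\cK)_z\to\{\text{germs of sections of $\cK$ at $0$}\}. \]
It is integration over the torus in the fibres of $a$. For twists $r_i''$ of the $r_i$, let $\cS$ be the Satake sheaf of $\boxtimes_i(r_i'')^{\boxtimes n_i}$ over $X^n$. Over $(y,\ldots,y)$, the determinant gives a morphism $\det$ from $\cS$ to the skyscraper sheaf at $t^\mu$. From now on we replace $\cK$ by $\cK_{-1}$ if signs require it; Proposition~\ref{rigid} allows both.

\begin{proposition}\label{Theta}
There are twists $r_i''$ of the $r_i$, independent of $\DD$ and belonging to a finite list independent of $\ell$, with the following property. Given $A$, for $\DD$ small there is an $L^+M^1$-equivariant morphism
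\[ \Theta:\ \cM\to\cS\otimes j_*a^*\cK\,[n-1-2e] \]
over the part $|a|<A$ of $\cT$, such that at every $z\in\cT_y$ the composite $(\det\otimes\res)\circ\Theta$ is $c_0k_0$ times the spherical trace. Here $c_0\in\Lambda^\times$ is independent of $z$.
\end{proposition}

The proof occupies the rest of this section.

\subsection{Reduction to rank one}\label{rankone} The statements here are \'etale local on the base, so we may suppose $G$ split. Choose a reduced word $w=s_n\cdots s_1$, where $s_j$ is the reflection in a simple root $\alpha_j$. Put $w_j=s_j\cdots s_1$, number the roots so that $\beta_j=w_{j-1}^{-1}\alpha_j$, and put $U_j=w_j^{-1}U^-w_j$. Then $U_0=N^-U_M^-$ and $U_n=N^+U_M^-$.

A point $g\in LG$ has Iwasawa components $\tau_j\in\Gr_T$, defined by $g\in LU_j\,\tau_j\,L^+G$. We have $\tau_j=\tau_{j-1}\beta_j^\vee(D_j)$ for effective divisors $D_j$. Fixing their degrees $\bm=(m_1,\ldots,m_n)$ defines locally closed strata \cite[\S~VI.3]{FS}. Put $|\bm|=\sum m_j$, $\nu(\bm)=\sum m_j\beta_j^\vee$ and $\one=(1,\ldots,1)$. Let $\add_\bm$ send $(D_j)\in\prod\Div^{m_j}$ to $\sum i_jD_j$.

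We apply this to two spaces. The first is the Zastava space $Z\to\Gr_M$ over $\Div^k$. It consists of the $g\in LN^-/L^+N^-$ lying in $LN^+\Phi\,L^+G$, where $\Phi\in\Gr_M$ and $\omega(\Phi)$ has the given divisor. The second is the open subspace $Y^B$ of the part of $Y$ over the semi-infinite orbit of $B_M^-$ of weight $\mu$, defined by
\[ \Phi\in LB_M^-,\qquad g\in LN^-L^+B_M^-\,t^{-\crho}\,\cI\ \cap\ \Phi\,LN^+L^+B_M^-\,\dot w^{-1}t^{-\crho}\,\cI. \]
On $Y^B$ the point $g$ determines $\Phi$, and $\nu(\bm)=\mu$. Let $\rho_N$ and $\rho_M$ be the half sums of the roots in $N^+$ and $U_M$.

\begin{lemma}\label{strata}
\begin{enumerate}
\item[(a)] The stratum $Z_\bm$ is smooth over $\prod\Div^{m_j}$, with connected fibres of dimension $\langle\rho_N-\rho_M,\nu(\bm)\rangle$.
\item[(b)] The stratum $Y^B_\bm$ is smooth of relative dimension $e$ over the pull-back of $\prod\Div^{m_j}$ to $B_d\setminus0$. A fibrewise dense open subset maps smoothly, with connected fibres, onto the space of $(h,a_1,\ldots,a_n)$. Here $h\in T$, $a_j$ is an equation of $D_j$ up to units equal to $1$ at $y$, and the level conditions are
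\[ \omega(h)\in\DD,\qquad \Big(\prod a_j^{i_j}\big/t^d\Delta\Big)(y)\in\DD. \]
On this subset $\cL=\cL_\psi(\sum a_j(y))^{\pm1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the Gindikin-Karpelevich argument. Write the component of $g$ in $LN^-$ as $u_{-\beta_n}(x_n)\cdots u_{-\beta_1}(x_1)$. The group $U_M^-$ and the factors with index greater than $j$ lie in $U_j$. So, once $x_1,\ldots,x_{j-1}$ are given, the condition on $\tau_j$ is a condition in ${\rm SL}_2$ on a translate $x$ of $x_j$, rescaled by $\beta_j(\tau_{j-1})$. It says that $x$ has polar divisor $D_j$. Modulo integral elements, such $x$ form a smooth connected space of dimension $m_j$. With the rescaling, the total dimension is
\[ \sum_j\Big(m_j+\sum_{k<j}m_k\langle\beta_j,\beta_k^\vee\rangle\Big)=\langle\rho_N-\rho_M,\nu(\bm)\rangle. \]
This proves (a).

After translation by $t^{\crho}$, the space $Y^B_\bm$ is obtained from $Z_\bm$ by passing to an open subset of a $B^-$-bundle and inducing from $L^+U_M^-$ to $t^{\crho}L^+U_M^-t^{-\crho}$. It is therefore smooth. Its dimension is $e$, because $\langle\rho_N,\mu\rangle=\sum\langle\beta_j,\crho\rangle$. The open subset in (b) is defined by $g\in LU_j\,\tau_j\dot w_j^{-1}\cI$ for all $j$, which is a non-empty Zariski open condition on the fibres of the $B^-$-bundle. On it, $\tau_j\in LT$ is defined up to elements of $L^+T$ equal to $1$ at $y$. We write $\tau_0=ht^{-\crho}$ and $\tau_j=\tau_{j-1}\beta_j^\vee(a_j)$.

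In ${\rm SL}_2$, comparing bottom rows shows that $u_{-\alpha}(x)\in LU_\alpha\,\alpha^\vee(a)\dot s^{-1}\cI$ if and only if $(ax,a)$ is integral and unimodular, and $(ax)(y)=1$. The factor in $\cI$ then reduces to $u_\alpha(a(y))$. For given $a$, such $x$ form, modulo $t$, a smooth connected space of dimension $\deg{\rm div}(a)$. So the induction used for (a) proves (b). It also shows that the two factors in $\cI$ differ by an element reducing to $u_{\alpha_n}(a_n(y))\cdots u_{\alpha_1}(a_1(y))$.
\end{proof}

\subsection{The Zastava sheaf}\label{zastava} Let $\mathcal Z$ be the direct image with compact supports of $\Lambda$ from $Z$ to $\Gr_M$, shifted by $\langle2\rho_N,\nu\rangle$ on the component of $\nu$. The constant term functor for $B_M^-$ is conservative and $t$-exact for the relative perverse $t$-structure. It detects local acyclicity and commutes with operations on the base \cite[\S\S~IV.6, VI.6, VI.7]{FS}. So by Lemma~\ref{strata}(a), $\mathcal Z$ lies in perverse degrees $\leq0$. Put $\cV={}^pH^0(\mathcal Z)$. Its weight $\nu$ part $\cV_\nu$, a sheaf on $\Div^k$, is the top cohomology of the union of the $Z_\bm$ with $\nu(\bm)=\nu$.

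The fibres of $Z$ are products of fibres over divisors $kx$ with one point. These extend, with their strata, over the ring of integers of a splitting field of $G$. Their cohomology can then be computed in the Witt vector Grassmannian, where they are perfect varieties. So the top cohomology has a basis indexed by irreducible components, and $\cW_F$ acts by a permutation times a Tate twist. In particular, $\cV_\nu$ is locally filtered with graded pieces $\add_{\bm*}\Lambda$, for $\nu(\bm)=\nu$. By purity, ${\rm Ext}^1(\add_{\bm*}\Lambda,\add_{\bm'*}\Lambda)=0$ when $|\bm|<|\bm'|$. So there is also such a filtration in the order of increasing $|\bm|$.

Over $\Div^i$, let $\mathcal P_i$ be the largest subobject of $\cV$ supported on the diagonal $X\subset\Div^i$. Its weight spaces are the pieces with $|\bm|=1$. Thus $\mathcal P_i$ is a Satake sheaf with weights the $\beta_j^\vee$ for $i_j=i$. As $\ell$ is large, it corresponds to a twist $r_i''$ of $r_i$. The description of the Weil action shows that $r_i''$ belongs to a finite list independent of $\ell$. It also shows that $\cV|_X$ is semisimple, so we can choose a retraction $\cV|_X\to\mathcal P_i$.

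Where the points of $X^n$ are distinct, factorization of $Z$ and these retractions give a morphism
\begin{equation}\label{VtoS}
 \add_\one^*\cV\to\cS.
\end{equation}
It extends uniquely to $X^n$, because the $!$-restriction of $\cS$ to the diagonals lies in perverse degrees $\geq2$ \cite[\S~VI.9]{FS}. It is $\fS$-equivariant.

For a sheaf $\cG$ near a constant $b\in B_d$, let $\Psi^k\cG$ be the stalk at $b$ of its $k$-th nearby cycles for $\theta$, formed with the tower of all Kummer coverings.

\begin{lemma}\label{near}
Let $\nu(\bm)=\mu$. Then $\Psi^k\add_{\bm*}\Lambda=0$ for $k\geq n-1$, except that $\Psi^{n-1}\add_{\one*}\Lambda=\Lambda$. The map $\Psi^{n-1}\cV_\mu\to\Lambda$ given by \eqref{VtoS} and $\det$ is non-zero.
\end{lemma}

\begin{proof}
Over $\prod\Div^{m_j}$, the function $\theta$ is a monomial in the functions $\theta:B_{m_j}\to\mathbb{A}^1$ with $m_j>0$, and these are smooth or pro-\'etale. So the nearby cycles are the cohomology of a diagonalizable group of dimension $\#\{j:m_j>0\}-1$. If $\bm\neq\one$ and $\nu(\bm)=\mu$, some $m_j$ is zero. If $\bm=\one$, the group is connected, since some $i_j$ is $1$. This proves the first statement.

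The morphism \eqref{VtoS} maps $\cV_\mu$ to the $\fS$-invariants in $\add_{\one*}$ of the weight $\mu$ space of $\bigotimes r_i^{\otimes n_i}$. Let $\mathcal R$ be the direct summand spanned by the tensors of weight vectors in which each $\beta_j^\vee$ occurs once. Then $\mathcal R\simeq\add_{\one*}\Lambda$, and $\det$ factors through $\mathcal R$. Since $\fS$ acts by the sign on both $\det$ and the torus class, $\det$ is $\pm|\fS|$ on $\Psi^{n-1}\mathcal R$.

Filter $\cV_\mu$ by increasing $|\bm|$. Over a divisor with $n$ distinct points in the image of $\add_\one$, the pieces with $|\bm|\leq n$ consist of tensors of weight vectors of the $\mathcal P_i$, with multiplicities $\bm$. So at such a point the piece $\bm=\one$ maps isomorphically to $\mathcal R$, and the others map to zero. The same is then true everywhere, as $\mathcal R$ is the underived direct image of its restriction to these points. By the first statement, $\Psi^{n-1}\cV_\mu\to\Psi^{n-1}\mathcal R$ is surjective.
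\end{proof}

\subsection{Construction of $\Theta$}\label{construct} Where $a\neq0$, the divisor $D$ avoids $y$. There $Y$ is the product of $Z$ and of a space $Y_y$ defined at $y$ alone. We restrict to the closed subspace $Y_0\subset Y_y$ where $\Phi t^\mu$ is integral at $y$.

On $Y_0$ the Iwasawa components of $g$ for $P^-$ and $P^+$ have the same degree, so $g\in LM\,L^+G$. Thus $g\in L^+M\,t^{-\crho}g_1$, where $g_1\in L^+G$ reduces into $B^-\cap\dot w^{-1}B^-U$. Its component in $U$ defines a map
\[ Y_0\to R=U\cap B^-\dot wB^-, \]
and $\cL$ is the pull-back of $\cL_\psi(\Sigma)^{\pm1}$. Without the level conditions, the fibres are the orbits of $L^+M$. They are smooth of dimension $e-n-\langle\rho_N,\mu\rangle$. The map $(g_j)\mapsto u_{\alpha_n}(g_n)\cdots u_{\alpha_1}(g_1)$ is an open immersion $\Gm^n\subset R$. The function $\kappa$ extends to $R$, as $\omega$ of the torus part of the Bruhat decomposition. One level condition is open on the fibres. By Lemma~\ref{strata}(b), the other reads $\kappa\in a\DD$.

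By Lemma~\ref{Kl}(a), forgetting supports and restricting from $R$ to $\Gm^n$ gives a map $(\kappa|_R)_!\cL\to\cK[1-n]$, which is the identity on the contribution of $\Gm^n$. We compose the trace along the fibres of $Y_0\to R$, this map, and the trace along $a\DD$. The last one is defined for small $\DD$ by Lemma~\ref{Kl}(b). Together with $\mathcal Z\to\cV$, we obtain
\begin{equation}\label{MtoV}
 \cM\to\cV\otimes a^*\cK\,[n-1-2e]\qquad\text{over }0<|a|<A.
\end{equation}
We pull back to $\cT$, compose with \eqref{VtoS}, and extend over $a=0$ by adjunction. As $\cS$ is universally locally acyclic, $j_*(\cS\otimes a^*\cK)=\cS\otimes j_*a^*\cK$ \cite[\S~IV.2]{FS}. This defines $\Theta$.

\subsection{The residue of $\Theta$} Fix $z\in\cT_y$, and put $b=\Delta(z)$. Both the spherical trace and $(\det\otimes\res)\circ\Theta$ are $L^+M^1$-invariant maps on $H_c^{2e}$ of the fibre of $Y$ over the central point. This fibre is covered by the $M^1$-translates of its intersection with $Y^B_b$. By Lemma~\ref{strata}(b), locally closed subspaces of these translates have no compactly supported cohomology above degree $2e$. So it suffices to compare the two maps on $H^{2e}_c(Y^B_b,\cL)$.

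\medskip

\noindent{\bf 1)} Over $b$, let $c_j$ be the leading coefficient of $a_j$. On the stratum $\bm$, the sheaf $\cL$ is $\cL_\psi^{\pm1}$ of the sum of the $c_j$ with $m_j=0$. The level condition on $\prod c_j^{i_j}$ can be solved for a $c_k$ with $m_k>0$, on a Kummer covering. So if $\bm\neq\one$, the sheaf $\cL$ is non-constant on every component, and $H^{2e}_c$ of the stratum vanishes. The stratum $\one$ is connected, and $\cL$ is trivial on it. Let $Y'$ be an open union of strata in which it is closed. Then $H_c^{2e}(Y'_b,\cL)$ is a line, spanned by the class $v$ restricting to the class of a point of the stratum $\one$. The image of $v$ spans $H^{2e}_c(Y^B_b,\cL)$.

The same holds without the level conditions, in which case the space does not depend on $b$. Its spherical locus is closed, non-empty and smooth of dimension $e$, so the spherical trace is non-zero on it. Hence the spherical trace of $v$ is non-zero and independent of $b$.

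\medskip

\noindent{\bf 2)} Over $a\neq0$, the factor of $Y^B$ at $y$ lies in $Y_0$, and the strata of $Y^B$ are those of the factor $Z$. So the weight $\mu$ part of \eqref{MtoV} respects the filtrations by strata. Let $\cV'\subset\cV_\mu$ correspond to $Y'$. By Lemma~\ref{near}, $\Psi^{n-1}\cV'=\Psi^{n-1}\add_{\one*}\Lambda=\Lambda$. This line surjects onto $\Psi^{n-1}\cV_\mu$, so $\det$ is non-zero on it. By Lemma~\ref{Kl}(b), $\cK$ factors out of nearby cycles, and $\res$ is the map to $\Psi^{n-1}\Lambda\otimes\Psi^0\cK$. So it remains to compute the residue of $v$ on the stratum $\one$ alone.

Write $\Delta=\prod\delta_j^{i_j}$ with $\delta_j\in B_1$ close to constants, and $a_j=c_jt\delta_j$. Then $a_j(y)=c_j\theta(\delta_j)$, and the level condition is $\prod c_j^{i_j}\in\DD$. On this stratum, \eqref{MtoV} is push-forward along $(a_j(y))\in\Gm^n\subset R$. The class $v$ is represented by the section $c=(1,\ldots,1)$. Its image is therefore the adjunction map $\cL\to\kappa^!\kappa_!\cL$ in the coordinates $\theta(\delta_j)$, applied to the trivialization of $\cL$ at the origin. By the definition of $k_0$, the residue of this class is $k_0$. This proves Proposition~\ref{Theta}. \qed

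\section{Proof of Theorem~\ref{twist}}\label{prooftwist}

\subsection{} Choose an infinite set of primes $\ell$ for which Proposition~\ref{Theta} gives the same twists $r''_i$. Define $r_i'$, an unramified twist of $r_i''$, by $r_i'\circ\phi_\pi=r_i''\circ\phi_{\pi^-}$. It does not depend on $\pi$. Put $\sigma_i=r_i'\circ\phi_\pi$, and number the constituents $\varsigma_l$ so that $i(1)=1$.

Let $\chi_1\neq\chi_2$ be characters of $\mathcal{O}_F^\times$ with $\chi_1(-1)=\chi_2(-1)$, and let $K'$ be an open subgroup on which both are trivial. Start from the function $\chi_1-\chi_2$ on $\mathcal{O}_F^\times$ for $l=1$, and from the characteristic function of $K'$ for $l>1$. Let $h_l$ be obtained by applying to it a non-zero Laurent polynomial $Q_l$ in the translation by $\varpi$. Since $\chi_1-\chi_2$ vanishes on $\pm K'$, condition (c) of Proposition~\ref{rigid} holds.

For $Q_l$ sufficiently divisible, \eqref{fh} defines $f_l\in C_c^\infty(F^\times)$, hence $f\in C_c^\infty(\cT_y)$. Let $\varphi(b)\,d^\times b$ be the push-forward of $f(z)\,dz$ by $\Delta$. Then
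\begin{equation}\label{phihat}
 \widehat\varphi(\chi)=\pm\,Q(\chi(\varpi))\Big/\prod_i\gamma(1,\sigma_i\otimes\chi^i,\psi)
\end{equation}
when $\chi$ restricts to $\chi_1$ or $\chi_2$, with opposite signs in the two cases, and $\widehat\varphi(\chi)=0$ otherwise. By varying $Q_1$ we can take for $Q$ any multiple of a fixed Laurent polynomial. We choose that polynomial so that $\widehat\varphi(\chi)J(\pi_\chi)$ is regular, which is possible because $J$ is rational \cite[\S~IV.1]{Wa}. We fix such a $Q$ with algebraic coefficients, and then a large $\ell$ in our set.

\subsection{} Let $\mathsf T$ be the Hecke operator with kernel $\cS$, followed by restriction to the basic stratum of $t^\mu$, whose group is $M(F)$. Put
\[ H=\tau_{\leq0}R{\rm Hom}_{M(F)}(\mathsf T\pi^-,\pi^-). \]
It is a bounded complex of finite-dimensional representations of $\cW_F^n\rtimes\fS$, because Hecke operators preserve compact objects \cite[\S~IX.2]{FS}.

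By fusion, the sign-isotypic part of $\mathsf T\pi^-$ is the central Hecke operator of $\bigotimes\det r_i$ applied to $\pi^-$, which is $\pi^-$. So the sign-isotypic part of $H$ is the line spanned by $\mathsf v=\det$. For $x\in\Lambda[\cW_F]$, the element $x^{\otimes n_i}$ acts on this line by an excursion operator, with value $\det(x\,|\,\sigma_i^\vee)$. The identity $\bigwedge^{n_i+1}r_i=0$ gives the Cayley-Hamilton relation: on each factor of the $i$-th block, $x$ satisfies its characteristic polynomial on $\sigma_i^\vee$. So conditions (a) and (b) of Proposition~\ref{rigid} hold. We take $A$ as in that proposition, and then $\DD$ as in Proposition~\ref{Theta}, small enough that $\varphi$ is $K$-invariant.

Let $\eta\in H_c^{2e}(\cY,\cF)$. We pull it back to the part $|a|<A$ of $\cT$ and apply $\Theta$, by means of \S~\ref{model}. We then pass from the homology of $M^1(F)\times M^1(F)$ to that of $M(F)\times M(F)$. We obtain a class of degree $n-1$ with coefficients in $H^\vee\otimes j_*a^*\cK$. Cup product and the trace along $a$ turn it into a morphism
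\[ u_\eta:\ R^{n-1}a_!H\to\cK\qquad\text{over }0<|a|<A. \]
The trace along $B_1\to\mathbb{A}^1$ uses the additive Haar measure of $F$. So Proposition~\ref{Theta} gives, up to a non-zero constant,
\[ u_\eta(\iota(f,\mathsf v))=k_0\int_{\cT_y}f(z)\,s_\eta(\Delta(z))\,dz=k_0\int\varphi(b)\,s_\eta(b)\,d^\times b. \]
The left side is zero by Proposition~\ref{rigid}, and $k_0\neq0$. By Proposition~\ref{vanish}, the algebraic number $\int\widehat\varphi(\chi)\Gamma(\pi_\chi)\,d\chi$ vanishes modulo a prime above $\ell$. This holds for infinitely many $\ell$, so the number is zero.

Write $c_k$ for $c(\pi,\chi)$, as a rational function of $\chi(\varpi)$, when $\chi$ restricts to $\chi_k$. By \eqref{phihat}, the Laurent polynomial $Q\cdot(c_1-c_2)$ has zero constant term. This remains true when $Q$ is multiplied by any monomial, so $c_1=c_2$. \qed

\section{Consequences}\label{consequences}

\subsection{$L$-functions and $\varepsilon$-factors} For tempered generic $\pi$, the function $L(s,\pi,r_i)^{-1}$ is defined as the numerator of $\gamma(s,\pi,r_i,\psi)$, and the $\varepsilon$-factor is then determined by $\gamma$ and $L$ \cite[\S~7]{Sh90}. The factors of a bounded parameter of the Weil-Deligne group satisfy the same rule. Theorem~\ref{main} therefore gives:

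\begin{corollary}\label{Leps}
Let $\pi$ be tempered and generic, and let $\phi$ be a bounded parameter with semisimplification $\phi_\pi$. Then $L(s,\pi,r_i)=L(s,r_i\circ\phi)$ and $\varepsilon(s,\pi,r_i,\psi)=\varepsilon(s,r_i\circ\phi,\psi)$.
\end{corollary}

We do not construct such a $\phi$ here. For general linear groups it is provided by the local Langlands correspondence.

\subsection{Groups of $\GL_n$-kind} Following \cite{HL}, a group is of $\GL_n$-\emph{kind} if it is a product of restrictions of scalars of general linear groups of rank at most $n$. An \emph{LS-representation} of its $L$-group is the pull-back of some $r_i$ by an $L$-map inducing an isogeny on derived groups. Factors of non-tempered representations are defined through the Langlands classification, with which the correspondence is compatible \cite[\S~4]{HL}. Theorem~\ref{main}, property (v) and Corollary~\ref{Leps} extend the main theorem of \cite{HL} from $n=2$ to all $n$.

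\begin{corollary}
Let $r$ be an LS-representation for a group of $\GL_n$-kind over $F$. Let $\pi$ be an irreducible smooth representation, with Langlands parameter $\phi$. Then
\begin{align*}
 \gamma(s,\pi,r,\psi)&=\gamma(s,r\circ\phi,\psi),\\
 L(s,\pi,r)&=L(s,r\circ\phi),\\
 \varepsilon(s,\pi,r,\psi)&=\varepsilon(s,r\circ\phi,\psi).
\end{align*}
\end{corollary}

This includes the exterior cube of $\GL_6$, $\GL_7$ and $\GL_8$, and the triple products for $\GL_2\times\GL_2\times\GL_n$ and for $\GL_2\times\GL_3\times\GL_m$ with $m\leq5$.

\subsection{Plancherel measures} By \cite[Corollary~3.6]{Sh90}, the Plancherel measure of a generic representation is a product of Langlands-Shahidi factors. So we obtain, for generic representations, the formula conjectured by Langlands.

\begin{corollary}
Let $\pi$ be generic, and let $J'$ be the standard intertwining operator in the direction opposite to $J$. With the measures used in \cite{Sh90},
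\[ J'(\pi_\chi)\,J(\pi_\chi)=\prod_i\gamma(0,r_i\circ\phi_{\pi_\chi},\psi)^{-1}\,\gamma(0,r_i^\vee\circ\phi_{\pi_\chi},\overline\psi)^{-1} \]
as rational functions of $\chi$.
\end{corollary}

\end{document}
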